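\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Hi}{\mathbb H}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[The Michael--Simon inequality in the Heisenberg group]{The Michael--Simon inequality and the imaginary curvature of a hypersurface in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For smooth hypersurfaces in the Heisenberg group $\Hi^n$, $n\ge2$, we prove a Michael--Simon inequality with a constant depending only on $n$. In it the mean curvature is accompanied by the ``imaginary curvature'', which Arcozzi and Ferrari found in the Hessian of the distance from a surface. This second curvature cannot be omitted: we show that the isoperimetric inequality fails for minimal hypersurfaces.
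\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This article is about the Sobolev and isoperimetric inequalities on a hypersurface $S$ of the Heisenberg group, and about the notion of curvature which has to appear in them. On a $k$-dimensional submanifold of Euclidean space with mean curvature $H$, Michael and Simon \cite{MS} and Allard \cite{Al} proved that
\begin{equation}\label{classical}
\|f\|_{L^{k/(k-1)}}\le C\int\big(|\nabla f|+|H||f|\big),
\end{equation}
with a constant independent of the submanifold. See \cite{Br} for the sharp form. We settle the problem of whether \eqref{classical} has a counterpart in the Heisenberg group.

Let $\Hi=\Hi^n$, let $Q=2n+2$ be its homogeneous dimension, and set
$$k=Q-1=2n+1.$$
A hypersurface $S\subset\Hi$ carries the {\bf horizontal perimeter measure} $\sigma$, which is homogeneous of degree $k$, and the {\bf tangential horizontal gradient} $\nabla_S$.

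\begin{theorem}\label{Tmain}
Let $n\ge2$, let $S$ be a smooth embedded hypersurface in $\Hi^n$, and let $f$ be a Lipschitz function with compact support in $S$. Then
\begin{equation}\label{MS}
\Big(\int_S|f|^{\frac k{k-1}}\,d\sigma\Big)^{\frac{k-1}k}\le C(n)\int_S\Big(|\nabla_Sf|+\sqrt{h^2+p^2}\,|f|\Big)\,d\sigma,
\end{equation}
where $h$ is the mean curvature and $p$ is the imaginary curvature of $S$.
\end{theorem}

Characteristic points are allowed. If $f$ approximates the indicator function of a compact domain $D\subset S$, we obtain
\begin{equation}\label{isop}
\sigma(D)^{\frac{k-1}k}\le C(n)\Big(\sigma_\partial(\partial D)+\int_D\sqrt{h^2+p^2}\,d\sigma\Big),
\end{equation}
where $\sigma_\partial$ is the horizontal boundary measure. The literal analogue of \eqref{classical}, with $h$ alone, is false, even when $h$ vanishes identically.

\begin{theorem}\label{Tcounter}
Let $n\ge2$. For every integer $N\ge100$ there is a compact embedded smooth hypersurface $S_N\subset\Hi^n$, with piecewise smooth boundary and without characteristic points, such that
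$$h\equiv0,\qquad\sigma(S_N)\ge c(n)N^{3/2},\qquad\sigma_\partial(\partial S_N)\le C(n)N\log N.$$
In particular $\sigma(S_N)^{(k-1)/k}/\sigma_\partial(\partial S_N)\to\infty$.
\end{theorem}

Let us explain the terms in the statements. If $S=\{g=0\}$, then away from the characteristic points the {\bf horizontal normal}, the {\bf mean curvature} and the {\bf imaginary curvature} are
\begin{equation}\label{defhp}
\nu=\frac{\nabla g}{|\nabla g|},\qquad h=\dv\nu,\qquad p=\frac{Tg}{|\nabla g|}.
\end{equation}
Here $\nabla$ is the horizontal gradient and $T$ is the vertical derivative. The function $p$ depends only on the Euclidean tangent plane. It was the observation of Arcozzi and Ferrari \cite{AF1,AF2} that it should nevertheless be regarded as a curvature, on the same footing as $h$. They proved that in $\Hi^1$ the horizontal Hessian of the signed distance $\delta_S$ is, on $S$,
$$\Hess\delta_S=(I-\nu\otimes\nu)(hI+pJ),$$
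where $J$ is the symplectic matrix. This is our starting point. The structure of $\Hess\delta_S$ shows, in every dimension, that $(hI+pJ)\nu$ plays the role of the mean curvature vector. Its length is the weight in \eqref{MS}. Its tangential part $pJ\nu$ is a force which survives on minimal hypersurfaces, and in Theorem \ref{Tcounter} this force does the work which in Euclidean space has to be done by the boundary.

The integration by parts formulae on hypersurfaces of Carnot groups are developed in \cite{DGN1}. In Euclidean space they lead to \eqref{classical} through the monotonicity formula. Danielli, Garofalo and Nhieu \cite{DGN2} proved monotonicity for the graphical strips of $\Hi^1$, but we know of no such formula for general hypersurfaces in $\Hi^n$, $n\ge2$. The work closest to ours is that of Montefalcone \cite{Mo1,Mo2}, who studied analogues of \eqref{classical} in Carnot groups. To our knowledge, the inequalities available so far contain further terms, in which vertical components of the normal of $S$, or of the conormal of $\partial S$, are multiplied by the size of $S$. No such term appears in \eqref{isop}. For intrinsic Lipschitz graphs in $\Hi^n$, $n\ge2$, there is a Poincar\'e inequality whose constant depends on the Lipschitz constant \cite{CMPS}. The recent papers \cite{CKL}, on the sharp isoperimetric inequality for sets, and \cite{FPV}, on the total mean curvature in $\Hi^1$, concern different inequalities.

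Our substitute for the monotonicity formula is Theorem \ref{Tmono}: the {\it average of the logarithm} of the density ratio is monotone, up to a bounded error. The density ratio itself is monotone up to a second vertical derivative, and vertical derivatives are square summable over the scales. Several ingredients have precedents. Vector fields of the form $Az+BJz$ were used for monotonicity by Schoen and Wolfson \cite{SW}, and entropy inequalities on submanifolds appear in \cite{Ec}. Freezing the direction of a measure which satisfies a differential constraint is the idea of \cite{DR,DMMPR}. Our square function is modelled on that of \cite{Wi}, and Lemma \ref{Lvert} is a relative of the vertical versus horizontal inequalities of \cite{LN}. Theorem \ref{Tcounter} uses the random polynomials of \cite{Ko} and a perforation argument in the spirit of \cite{CM}.

The restriction $n\ge2$ in Theorem \ref{Tmain} is necessary, see Section \ref{secvert}. We do not find the best constant in \eqref{MS}, and we do not decide whether a pointwise monotonicity formula holds for minimal hypersurfaces without boundary.

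\smallskip

The article is organized as follows. Section 2 fixes the notation and derives the first variation from the Hessian of the distance. Theorem \ref{Tmain} is proved in Section 3. In Section 4 we show how mean curvature can be exchanged for boundary. Section 5 contains the examples, including the proof of Theorem \ref{Tcounter}.

{\bf Note on the constants.} The letters $c,C$ denote positive constants which depend only on $n$. We write $A\asymp B$ for $cB\le A\le CB$.

\section{Notation and preliminaries}
We identify $\RR^{2n}$ with $\CC^n$, write $\langle\cdot,\cdot\rangle$ for the real scalar product and set $Jz=-iz$. The {\bf Heisenberg group} is $\RR^{2n}\times\RR$ with the product
$$(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\langle Jz,z'\rangle\big).$$
Our $t$ is one quarter of the coordinate used in \cite{AF2}. The left invariant vector fields are
$$T=\partial_t,\qquad X_j=\partial_{z_j}+\tfrac12(Jz)_jT\quad(1\le j\le2n),\qquad[X_j,X_l]=-J_{jl}T.$$
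The {\bf dilation} of $x=(z,t)$ by $r>0$ is written $rx=(rz,r^2t)$. We denote by $d$ the Carnot--Carath\'eodory distance and by $B(x,r)$ its open balls, whose volume is $cr^Q$.

A horizontal vector field is identified with a map $Y:\Hi\to\RR^{2n}$. We set
$$\nabla u=(X_ju)_j,\qquad DY=(X_jY_i)_{ij},\qquad\dv Y=\tr DY,\qquad\Hess u=D\nabla u.$$
The array of all horizontal derivatives of order $l$ is $\nabla^lu$. For matrices, $A:B=\sum A_{ij}B_{ij}$. The commutation relations read
\begin{equation}\label{antisym}
\Hess u-(\Hess u)^{tr}=(Tu)\,J.
\end{equation}

Let $S$ be a smooth embedded hypersurface, locally of the form $\{g=0\}$ with $dg\ne0$. A point is {\bf characteristic} if $\nabla g=0$ there. The measure $\sigma$ is the Euclidean surface measure multiplied by $|\nabla g|/|dg|$. With $\nu$ as in \eqref{defhp}, let
$$\Pi=I-\nu\otimes\nu,\qquad\nabla_Sf=\Pi\nabla f.$$
The vector $(hI+pJ)\nu$ does not depend on the orientation. If a face of the boundary of $D\subset S$ is a regular level set $\{\varphi=0\}$, the {\bf boundary measure} $\sigma_\partial$ on it is the limit, as $\eps\to0$, of $\eps^{-1}|\nabla_S\varphi|\,\sigma$ restricted to $\{0<\varphi<\eps\}$. Lipschitz functions on $S$ are meant in the Euclidean sense.

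The dilates of $S$ around a noncharacteristic point converge locally in $C^1$ to a vertical hyperplane, and the convergence is locally uniform in the point. Hence, for $x$ in a compact set of noncharacteristic points and all sufficiently small $r$,
\begin{equation}\label{lower}
\sigma(B(x,r))\ge cr^k.
\end{equation}

Near a noncharacteristic point the {\bf signed distance} $\delta_S$ is a smooth defining function of $S$, and $|\nabla\delta_S|=1$; see \cite{AF1,Ri}. We only need the existence of a defining function with this property, which also follows from the method of characteristics. The first part of the next proposition is the portion of the formula of \cite{AF2} which we use. The second part is known \cite{DGN1}.

\begin{proposition}\label{Pfirst}
At the noncharacteristic points of $S$,
$$\tr\Hess\delta_S=h,\qquad(\Hess\delta_S)\,\nu=pJ\nu.$$
If $f$ is Lipschitz with compact support in the noncharacteristic part of $S$, and $Y$ is a smooth horizontal field, then
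\begin{equation}\label{first}
\int_S(\Pi:DY)f\,d\sigma=\int_S\big\langle Y,\ f\,(hI+pJ)\nu-\nabla_Sf\big\rangle\,d\sigma.
\end{equation}
\end{proposition}

\begin{proof}
Take $g=\delta_S$ in \eqref{defhp}, so that $\nu=\nabla\delta_S$, $h=\tr\Hess\delta_S$ and $p=T\delta_S$. Differentiating $|\nabla\delta_S|^2=1$ gives $(\Hess\delta_S)^{tr}\nu=0$. Then \eqref{antisym} gives $(\Hess\delta_S)\nu=pJ\nu$.

Suppose that $Y$ is supported near a noncharacteristic point. The field $Y'=Y-\langle Y,\nu\rangle\nu$ is tangent to the level sets of $\delta_S$, so $\int\chi(\delta_S)\dv Y'\,dx=0$ for all smooth $\chi$. By the coarea formula, $\int_S\dv Y'\,d\sigma=0$. On $S$,
$$\dv Y'=\Pi:DY-\langle Y,(\Hess\delta_S)\nu\rangle-h\langle Y,\nu\rangle.$$
Replacing $Y$ by $fY$, we obtain \eqref{first} by a partition of unity and by approximation of $f$.
\end{proof}

We shall use the weights
$$K_r(x,y)=\big(1+d(x,y)/r\big)^{-Q-2}.$$
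For $\ell\in\mathbb Z$ let $\{x_i\}_{i\in I_\ell}$ be a maximal $2^\ell$-separated subset of $\Hi$, the index sets being disjoint. For $i\in I_\ell$ put $r_i=2^\ell$ and $K_i=K_{r_i}(x_i,\cdot)$.

\begin{lemma}
For all $y\in\Hi$ and $r\ge2^\ell$,
\begin{equation}\label{sum}
\sum_{i\in I_\ell}\big(1+d(x_i,y)/r\big)^{-Q-1}\le C(r/2^\ell)^Q.
\end{equation}
For every finite measure $\mu$, all $y\in\Hi$ and all $r>0$,
\begin{equation}\label{schur}
\int\frac{K_r(x,y)}{\mu(B(x,r))}\,d\mu(x)\le C.
\end{equation}
\end{lemma}

\begin{proof}
A ball of radius $s\ge2^\ell$ contains at most $C(s/2^\ell)^Q$ of the points $x_i$, which gives \eqref{sum}. For \eqref{schur} choose $r/4<2^\ell\le r/2$. The balls $B(x_i,r_i)$, $i\in I_\ell$, cover $\Hi$, and $B(x,r)\supset B(x_i,r_i)$ when $x\in B(x_i,r_i)$. Thus the $i$-th ball contributes at most $CK_r(x_i,y)$, and we apply \eqref{sum}.
\end{proof}

\section{The Sobolev inequality on a smooth hypersurface}
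We deduce Theorem \ref{Tmain} from a statement about measures, in which the hypersurface no longer appears.

\begin{theorem}\label{Tmono}
Let $n\ge2$. Let $\mu\neq0$ and $\tau$ be finite measures on $\Hi^n$, with $\mu$ compactly supported. Let $\nu$ be a Borel field of horizontal unit vectors and $\Pi=I-\nu\otimes\nu$. Assume that
\begin{equation}\label{hyp}
\Big|\int\Pi:DY\,d\mu\Big|\le\int|Y|\,d\tau
\end{equation}
for all smooth horizontal fields $Y$. Then, for $0<\rho<R$,
\begin{equation}\label{mono}
\int\log\frac{\mu(B(x,\rho))}{\rho^k}\,d\mu(x)\le\int\log\frac{\mu(B(x,R))}{R^k}\,d\mu(x)+C\big(\mu(\Hi)+R\,\tau(\Hi)\big).
\end{equation}
\end{theorem}

The integrals are finite by \eqref{schur}. The point is that the error does not grow with the number of scales between $\rho$ and $R$.

The proof requires three lemmas, in which the hypotheses of Theorem \ref{Tmono} are in force. For a function $\phi$ on $\Hi$ we write
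$$\phi_r(x,y)=r^{-k}\phi\big(r^{-1}(x^{-1}y)\big).$$

\begin{lemma}\label{Lpoint}
There are $\phi\in C_c^\infty(\Hi)$, with $\phi\ge0$ and $\phi(0)>0$, and a matrix valued $\Psi\in C_c^\infty(\Hi)$, both depending only on $n$, such that the functions
$$\theta_r(x)=\int\phi_r(x,y)\,d\mu(y),\qquad\Xi_r(x)=\int\Psi_r(x,y):\Pi(y)\,d\mu(y)$$
satisfy
\begin{equation}\label{point}
-r\partial_r\theta_r(x)\le r^4T^2\Xi_r(x)+Cr^{1-k}\int K_r(x,y)\,d\tau(y).
\end{equation}
\end{lemma}

\begin{proof}
Let $s=|z|^2/2$. Fix a smooth convex function $a(s)$ which vanishes for $s\ge1$ and has $a'(0)<0$. Fix an even function $b(t)\ge0$ in $C_c^\infty(\RR)$ with $b(0)>0$. Since $tb(t)$ is odd, it has a compactly supported primitive $b_1$. Set
$$\phi=-a'b,\qquad Y=-a'b\,z+\tfrac12ab'Jz,\qquad\Psi=-\frac{2a'b_1}{2n-1}\,I-\frac{ab}4\,Jz\otimes Jz.$$
A function $A(s,t)$ has gradient $\nabla A=A_sz+\frac12A_tJz$. In $\Pi:DY$ the two terms containing $\langle\Pi z,Jz\rangle$ therefore cancel, and for every unit vector $\nu$
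$$\Pi:DY=(2n-1)\phi-a''b\,\big(|z|^2-\langle\nu,z\rangle^2\big)+\tfrac14ab''\langle\Pi Jz,Jz\rangle.$$
Since $k=2n+1$ and $2\phi+2t\phi_t=-2a'b_1''$, it follows that
$$k\phi+\langle z,\partial_z\phi\rangle+2t\phi_t=\Pi:DY+\Pi:T^2\Psi-a''b\,\langle\nu,z\rangle^2.$$
We drop the last term, which is nonpositive. We evaluate at $r^{-1}(x^{-1}y)$ with $\nu=\nu(y)$, multiply by $r^{-k}$ and integrate in $d\mu(y)$. The left side becomes $-r\partial_r\theta_r(x)$, and the term with $\Psi$ becomes $r^4T^2\Xi_r(x)$. For the remaining term we apply \eqref{hyp} to the field $y\mapsto rY_r(x,y)$.
\end{proof}

Let $M_i=\int K_i\,d\mu>0$. Denote by $\mathcal T_i^j$ the set of smooth functions $\psi$, scalar or matrix valued, such that
$$|\nabla^l\psi|\le r_i^{-l}K_i\quad\text{on }\Hi,\qquad0\le l\le j.$$
The next lemma holds for any finite measure. No doubling condition is needed.

\begin{lemma}\label{Lbessel}
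For $u\in L^2(\mu)$ let
$$u_i=\frac1{M_i}\int uK_i\,d\mu,\qquad\alpha_i(u)=\frac1{M_i}\sup_{\psi\in\mathcal T_i^1}\Big|\int\psi\,(u-u_i)\,d\mu\Big|,$$
with scalar $\psi$. Then $\sum_i\alpha_i(u)^2M_i\le C\int u^2\,d\mu$, the sum running over all scales.
\end{lemma}

\begin{proof}
Choose any $\psi_i\in\mathcal T_i^1$ and let $g_i=\psi_i-K_iM_i^{-1}\int\psi_i\,d\mu$. Then $\int\psi_i(u-u_i)\,d\mu=\int g_iu\,d\mu$. Moreover $\int g_i\,d\mu=0$, $|g_i|\le2K_i$, and
\begin{equation}\label{lip}
|g_i(y)-g_i(y')|\le C\,\frac{d(y,y')}{r_i}K_i(y)\qquad\text{if }d(y,y')\le r_i.
\end{equation}
By duality it suffices to prove, for finite sums, that
\begin{equation}\label{gram}
\int\Big(\sum a_ig_i\Big)^2d\mu\le C\sum a_i^2M_i.
\end{equation}

Let $\ell'\le\ell$, $\lambda=2^{\ell'-\ell}$ and $i\in I_\ell$. We claim that
\begin{equation}\label{claim}
\sum_{j\in I_{\ell'}}|g_i(y)-g_i(x_j)|\,K_j(y)\le C\lambda K_i(y).
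\end{equation}
For the terms with $d(x_j,y)\le r_i$ this follows from \eqref{lip} and \eqref{sum}. For the other terms, $K_j(y)\le C\lambda^{Q+2}K_{r_i}(x_j,y)$. One of $d(x_i,x_j)$ and $d(x_j,y)$ is at least $d(x_i,y)/2$, so
$$\big(K_i(y)+K_i(x_j)\big)K_{r_i}(x_j,y)\le CK_i(y)\big(K_i(x_j)+K_{r_i}(x_j,y)\big).$$
By \eqref{sum} these terms add up to at most $C\lambda^{Q+2}\lambda^{-Q}K_i(y)$. This proves \eqref{claim}.

Put $\Gamma_{ij}=|\int g_ig_j\,d\mu|$. Since $g_j$ has mean zero, \eqref{claim} gives $\sum_{j\in I_{\ell'}}\Gamma_{ij}\le C\lambda M_i$. The bound $|g_ig_j|\le4K_iK_j$ and \eqref{sum} give $\sum_{i\in I_\ell}\Gamma_{ij}\le CM_j$. With $A_\ell^2=\sum_{I_\ell}a_i^2M_i$, the Cauchy--Schwarz inequality yields
$$\sum_{i\in I_\ell,\ j\in I_{\ell'}}|a_i||a_j|\Gamma_{ij}\le C\,2^{(\ell'-\ell)/2}A_\ell A_{\ell'}.$$
Summing over $\ell'\le\ell$ we obtain \eqref{gram}.
\end{proof}

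We now control the vertical derivatives. This is the only place where $n\ge2$ is used.

\begin{lemma}\label{Lvert}
Let
$$\beta_i=\frac{r_i^2}{M_i}\sup_{\Upsilon\in\mathcal T_i^3}\Big|\int T\Upsilon:\Pi\,d\mu\Big|,$$
with matrix valued $\Upsilon$. Then $\sum_{r_i\le R}\beta_i^2M_i\le C\big(\mu(\Hi)+R\,\tau(\Hi)\big)$.
\end{lemma}

\begin{proof}
Let $\bar\Pi=M_i^{-1}\int\Pi K_i\,d\mu$, and let $\alpha_i$ be the sum of the numbers $\alpha_i(u)$ over the entries $u$ of $\Pi$. We have $\bar\Pi=I-\omega$, where $\omega$ is symmetric, nonnegative and of trace one. Hence
$$2\gamma:=(\bar\Pi J\bar\Pi):J=\tr\big((I-\omega)(I-J\omega J^{tr})\big)\ge2n-2\ge2.$$
Given $\Upsilon\in\mathcal T_i^3$, put $\psi=\Upsilon:\bar\Pi$ and $Y=-\gamma^{-1}J\bar\Pi\nabla\psi$. The constant matrix $\bar\Pi J\bar\Pi$ is antisymmetric, so it sees only the antisymmetric part \eqref{antisym} of the Hessian:
$$\bar\Pi:DY=-\frac1\gamma\sum_{j,l}(\bar\Pi J\bar\Pi)_{jl}X_jX_l\psi=T\psi.$$
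Therefore
$$\int T\Upsilon:\Pi\,d\mu=\int(T\Upsilon-DY):(\Pi-\bar\Pi)\,d\mu+\int\Pi:DY\,d\mu.$$
The entries of $r_i^2(T\Upsilon-DY)$ lie in $C\mathcal T_i^1$, and $|Y|\le CK_i/r_i$. By \eqref{hyp},
$$\beta_i\le C\alpha_i+Ce_i,\qquad e_i=\frac{r_i}{M_i}\int K_i\,d\tau.$$
Trivially $\beta_i\le C$ as well, so $\beta_i^2\le C\alpha_i^2+Ce_i$. Lemma \ref{Lbessel} gives $\sum\alpha_i^2M_i\le C\mu(\Hi)$, and \eqref{sum} gives $\sum_{r_i\le R}e_iM_i\le CR\,\tau(\Hi)$.
\end{proof}

Since $I:\Pi=2n-1$, we have in particular
\begin{equation}\label{scalar}
r_i^2\Big|\int T\psi\,d\mu\Big|\le C\beta_iM_i\qquad\text{for scalar }\psi\in\mathcal T_i^3.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Tmono}]
We first attach a tail to $\theta_r$. Let
$$\Theta_r(x)=3r^3\int_r^\infty\theta_s(x)\,\frac{ds}{s^4}=\int\Phi_r(x,y)\,d\mu(y),\qquad\Phi(\xi)=3\int_1^\infty\phi(s^{-1}\xi)\,\frac{ds}{s^{Q+3}}.$$
Then $r\partial_r\Theta_r=3(\Theta_r-\theta_r)$ and $\Phi\asymp K_1(0,\cdot)$. Each derivative of $\Phi$ along left or right invariant fields is bounded by a multiple of $K_1(0,\cdot)$. In particular
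\begin{equation}\label{Theta}
\Theta_r(x)\asymp r^{-k}\int K_r(x,y)\,d\mu(y)\ge cr^{-k}\mu(B(x,r)),
\end{equation}
and $q_r=\theta_r/\Theta_r$ takes values in $[0,C]$.

Fix a smooth $\chi:\RR\to[0,1]$ with $\chi(q)=0$ for $q\le1/2$ and $\chi(q)=1$ for $q\ge1$. Let $L(q)=\int_0^q\chi(s)\,ds/s$ and
$$E_r=\log\Theta_r+L(q_r),\qquad\zeta_r=L'(q_r)/\Theta_r\ge0.$$
Then $|E_r-\log\Theta_r|\le C$, and
$$-r\partial_rE_r=3\big(1-\chi(q_r)\big)(q_r-1)-\zeta_r\,r\partial_r\theta_r\le-\zeta_r\,r\partial_r\theta_r.$$
We insert \eqref{point} and integrate in $d\mu(x)$. As $\zeta_r\le C/\Theta_r$, the estimates \eqref{Theta} and \eqref{schur} give
\begin{equation}\label{dE}
-r\frac d{dr}\int E_r\,d\mu\le\int\zeta_r\,r^4T^2\Xi_r\,d\mu+Cr\,\tau(\Hi).
\end{equation}

Next we show that the integral on the right is quadratic in the numbers $\beta_i$. Let $2^\ell\le r<2^{\ell+1}$, $i\in I_\ell$ and $x\in B(x_i,2r_i)$, so that $\Theta_r(x)\asymp r^{-k}M_i$. Applying $rX_j$ in the variable $x$ to $\Psi_r(x,y)$ replaces $\Psi$ by a right invariant derivative of $-\Psi$. Applying $T$ in $x$ is the same as applying $-T$ in $y$. The same holds for $\phi$ and $\Phi$. As functions of $y$, the kernels $\Psi_r,\phi_r,\Phi_r$, and those obtained from them by at most three operations $rX_j$, lie in $Cr^{-k}\mathcal T_i^3$. By the definition of $\beta_i$ and by \eqref{scalar}, we have at $x$, for $0\le l\le3$,
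\begin{gather*}
r^l|\nabla^l(r^2T\Xi_r)|+r^2|T\theta_r|+r^2|T\Theta_r|\le C\beta_i\Theta_r,\\
r^l|\nabla^l\theta_r|+r^l|\nabla^l\Theta_r|\le C\Theta_r.
\end{gather*}
By the chain rule, $r^l|\nabla^l\zeta_r|\le C/\Theta_r$ and $r^2|T\zeta_r|\le C\beta_i/\Theta_r$. So the function $g=\zeta_r\,r^2T\Xi_r$ satisfies, on $B(x_i,2r_i)$,
\begin{equation}\label{gest}
r^l|\nabla^lg|\le C\beta_i\quad(0\le l\le3),\qquad\big|\zeta_r\,r^4T^2\Xi_r-r^2Tg\big|\le C\beta_i^2.
\end{equation}
Let $\{\varphi_i\}_{i\in I_\ell}$ be a smooth partition of unity with $\spt\varphi_i\subset B(x_i,2r_i)$ and $|\nabla^l\varphi_i|\le Cr_i^{-l}$ for $l\le3$. Then $\varphi_ig\in C\beta_i\mathcal T_i^3$, and a second use of \eqref{scalar} gives
$$\Big|\int r^2T(\varphi_ig)\,d\mu\Big|\le C\beta_i^2M_i.$$
We sum over $i$, and use the last inequality in \eqref{gest} together with $\mu(B(x_i,2r_i))\le CM_i$. The result is
$$\int\zeta_r\,r^4T^2\Xi_r\,d\mu\le C\sum_{i\in I_\ell}\beta_i^2M_i.$$

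Now integrate \eqref{dE} in $dr/r$ from $\rho$ to $R$. By Lemma \ref{Lvert},
$$\int\log\Theta_\rho\,d\mu\le\int\log\Theta_R\,d\mu+C\big(\mu(\Hi)+R\,\tau(\Hi)\big).$$
To obtain \eqref{mono}, we use \eqref{Theta} on the left. On the right we use
$$\int\log\frac{R^k\Theta_R(x)}{\mu(B(x,R))}\,d\mu(x)\le C\iint\frac{K_R(x,y)}{\mu(B(x,R))}\,d\mu(x)\,d\mu(y)\le C\mu(\Hi).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
We may assume that $f\ge0$. Write $\mathcal R(f)$ for the integral on the right of \eqref{MS}. Suppose first that $\spt f$ contains no characteristic point. We claim that
\begin{equation}\label{FK}
\int_Sf\,d\sigma\le C\,\sigma(\spt f)^{1/k}\,\mathcal R(f).
\end{equation}
Normalize $f$ so that $\mu=f\sigma$ is a probability measure. By Proposition \ref{Pfirst}, \eqref{hyp} holds with $\tau=(|\nabla_Sf|+\sqrt{h^2+p^2}\,f)\sigma$.

Let $N(\rho)$ be the cardinality of a maximal $\rho/2$-separated subset of $\spt f$. The balls of radius $\rho/2$ around its points cover $\spt f$, so $\int\mu(B(x,\rho))^{-1}d\mu\le N(\rho)$. The balls of radius $\rho/4$ are disjoint, so \eqref{lower} gives $\limsup_{\rho\to0}\rho^kN(\rho)\le C\sigma(\spt f)$. By Jensen's inequality the left side of \eqref{mono} is at least $-\log(\rho^kN(\rho))$. Letting $\rho\to0$, we find
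$$-\log\sigma(\spt f)\le-k\log R+C+CR\,\mathcal R(f)\qquad\text{for all }R>0.$$
Hence $\mathcal R(f)>0$, and the choice $R=1/\mathcal R(f)$ gives \eqref{FK}.

For $s>0$ let $f_s=(f-s)_+$. Applying \eqref{FK} to $f_s-f_{s+\eps}$ we get
$$\eps\,\sigma(f>s+\eps)\le C\,\sigma(f\ge s)^{1/k}\big(\mathcal R(f_s)-\mathcal R(f_{s+\eps})\big).$$
Thus $\sigma(f>s)^{(k-1)/k}\le-C\frac d{ds}\mathcal R(f_s)$ for almost every $s$. By Minkowski's inequality,
$$\|f\|_{L^{k/(k-1)}(\sigma)}\le\int_0^\infty\sigma(f>s)^{\frac{k-1}k}\,ds\le C\,\mathcal R(f).$$

Finally, let $f$ be general, with $\mathcal R(f)<\infty$. The function $\varpi=(1+p^2)^{-1/2}$, extended by zero at the characteristic points, is locally Lipschitz on $S$, since it equals $|\nabla g|/(|\nabla g|^2+(Tg)^2)^{1/2}$ when $S=\{g=0\}$. We apply the inequality to $f\eta_\eps$, where $\eta_\eps=\min\{1,(2\varpi/\eps-1)_+\}$. On $\spt f$ and for $\eps<1/2$, $|\nabla_S\eta_\eps|$ is bounded by a fixed multiple of $|p|\,1_{\{\varpi\le\eps\}}$. Since $\sigma(\varpi=0)=0$, dominated convergence gives $\int f|\nabla_S\eta_\eps|\,d\sigma\to0$, and \eqref{MS} follows.
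\end{proof}

\section{Mean curvature}
Here we prepare the proof of Theorem \ref{Tcounter} with two facts about the mean curvature. The first is that, for hypersurfaces invariant under a screw motion, it is a Riemannian quantity.

Consider a Riemannian manifold of dimension $m+1$ with a smooth {\bf weight} $\lambda>0$. The weighted area of a hypersurface $D$ and the weighted measure of its boundary are
$$|D|=\int_D\lambda\,d\mathcal H^m,\qquad|\partial D|=\int_{\partial D}\lambda\,d\mathcal H^{m-1}.$$
Integrals over $D$ are taken with respect to $\lambda\mathcal H^m$. The {\bf weighted mean curvature} $h$ is the divergence of the unit normal with respect to the weighted volume.

Let $W(z,t)=e^{2it}z$. On the open unit ball $\mathbb B\subset\CC^n$ define a Riemannian metric through its dual norm
$$|\xi|_w=|\xi-\langle\xi,iw\rangle\,iw|,\qquad w\in\mathbb B.$$
It is nondegenerate because $|w|<1$. Choose the weight so that the weighted volume is Lebesgue measure.

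\begin{lemma}\label{Lscrew}
Let $\Sigma\subset\mathbb B$ be a smooth embedded hypersurface and $S=W^{-1}(\Sigma)$. Then $S$ has no characteristic points, and its mean curvature is the weighted mean curvature of $\Sigma$. In the coordinates $(w,t)=(W,t)$, the measure $\sigma$ is the product of the weighted area and $dt$. If $D\subset\Sigma$ is a compact domain with piecewise smooth boundary and $D_L=W^{-1}(D)\cap\{0\le t\le L\}$, then
$$\sigma(D_L)=L|D|,\qquad\sigma_\partial(\partial D_L)\le L|\partial D|+|D|.$$
\end{lemma}

\begin{proof}
We have $dz\,dt=dw\,dt$. If $u=U\circ W$ and $\xi$ is the Euclidean gradient of $U$, then
$$\nabla u=e^{-2it}\big(\xi-\langle\xi,iw\rangle\,iw\big).$$
So the horizontal gradients of functions of $w$ have the same scalar products as the Riemannian gradients. By the coarea formula this identifies $\sigma$, and also $\sigma_\partial$ on the lateral boundary. In the coordinates $(w,t)$ the field $\nabla u/|\nabla u|$ has coefficients independent of $t$, and it projects onto the Riemannian unit normal of the level sets of $U$. Hence the two divergences agree. Each of the faces $t=0$ and $t=L$ has boundary measure at most $|D|/2$, because $|\nabla t|=|z|/2$.
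\end{proof}

The second fact is that mean curvature can be removed by making small holes, whose total boundary is controlled by $\int|h|$.

\begin{theorem}\label{Tholes}
Let $\Sigma$ be a smooth, embedded, two-sided hypersurface of dimension $m=2n-1\ge3$ in a weighted Riemannian manifold. Let $D\subset\Sigma$ be a compact domain with smooth boundary. Then there is a compact embedded smooth hypersurface $D'$, with piecewise smooth boundary and zero weighted mean curvature, such that
$$\tfrac12|D|\le|D'|\le2|D|,\qquad|\partial D'|\le2|\partial D|+C\Big(1+\int_D|h|\Big).$$
\end{theorem}

\begin{proof}
In this proof, derivatives, distances and balls are those of the Riemannian manifold $\Sigma$. We fix small constants $\eps\ll\eps_1$, depending only on $m$, and let a parameter $a$ tend to $0$. Constants $C_*$ may depend on all the data, but not on $a$.

{\it The holes.} Choose a relatively compact neighborhood $U$ of $D$, and a continuous function $\Lambda>|h|$ on $\overline U$, with $\int_U\Lambda\le1+\int_D|h|$. Let $D_1\subset U$ be a compact neighborhood of $D$. Define $b(x)$ by
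$$\Lambda(x)\,b(x)^m=\eps a^{m-1}.$$
Then $b\to0$ and $a/b\to0$ uniformly. By Vitali's lemma there are finitely many points $y_i\in D_1$ such that, with $b_i=b(y_i)$, the balls $B(y_i,b_i/10)$ are disjoint and the balls $B(y_i,b_i/2)$ cover $D_1$. By the uniform continuity of $\Lambda$, for small $a$ the balls $B(y_i,b_i)$ have overlap at most $C$, and
\begin{equation}\label{count}
\sum_i\lambda(y_i)\,a^{m-1}=\frac1\eps\sum_i\lambda(y_i)\Lambda(y_i)b_i^m\le\frac C\eps\int_U\Lambda.
\end{equation}
Let $\varrho(x)$ be the distance from $x$ to the nearest $y_i$. Choose a smooth compact domain $\Omega\subset D_1\cap\{\varrho>a\}$ which contains the $a/2$-neighborhood of $D\cap\{\varrho\ge2a\}$.

{\it The equation.} In Fermi coordinates, the normal graph of a small function $u$ has zero weighted mean curvature if and only if
$$\mathcal A(x,u,\nabla u):\nabla^2u=\mathcal B(x,u,\nabla u).$$
Here $\mathcal A$ is the inverse of the metric induced on the graph, $\mathcal B$ is smooth, and $|\mathcal B(x,0,0)|=|h(x)|$. We modify $\mathcal A(x,s,\xi)$ and $\mathcal B(x,s,\xi)$ by replacing $s$ with the nearest point $\hat s$ of $[-a,a]$, and $\xi$ with the nearest point of $\{|\xi|\le\eps_1\}$. Then $|\mathcal B|\le C_*$ and, for all $s$ and $\xi$,
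\begin{equation}\label{coeff}
|\mathcal A-I|\le C\min\{|\xi|,\eps_1\}^2+C_*a,\qquad|\mathcal B|\le|h|+C_*(a+|\xi|).
\end{equation}
If $\eps_1$ and $a$ are small, the local $W^{2,2m}$ estimates for the Laplacian, in the interior and at the boundary, hold for $\mathcal A:\nabla^2$ with constants independent of the modulus of continuity of $\mathcal A$. This is the perturbation argument in the proofs of \cite[Theorems 9.11 and 9.13]{GT}.

For $v\in C^1(\Omega)$ solve the linear problem
$$\mathcal A(x,v,\nabla v):\nabla^2u-u=\mathcal B(x,v,\nabla v)-\hat v,\qquad u|_{\partial\Omega}=0.$$
By the maximum principle and the estimates just recalled, the solutions lie in a bounded subset of $W^{2,2m}(\Omega)$, hence in a compact subset of $C^1(\Omega)$. Schauder's theorem gives a fixed point $u$. It is $C^2$ in the interior of $\Omega$, and
\begin{equation}\label{trunc}
\mathcal A(x,u,\nabla u):\nabla^2u=\mathcal B(x,u,\nabla u)+u-\hat u.
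\end{equation}

{\it The barrier.} For $r\ge a$ define the $C^2$ functions
$$G_i(r)=\eps\int_r^\infty\Big(\frac as\Big)^{m-1}\Big(1+\frac as\Big)\Big(1-\frac{s^m}{b_i^m}\Big)_+^2\,ds.$$
They vanish for $r\ge b_i$, and $0\le G_i\le2\eps a$ because $m\ge3$. Their Euclidean radial Laplacian $r^{1-m}(r^{m-1}G_i')'$ is nonnegative. For $r\le b_i/2$ it is at least
$$\tfrac12\eps a^mr^{-m-1}+2\Lambda(y_i).$$
Let $\bar u=C_0\eps a-\sum_iG_i(\operatorname{dist}(\cdot,y_i))$, with $C_0=C_0(m)$ chosen so that $\bar u\ge0$ on $\Omega$. Put $Z=a^m\varrho^{-m-1}$. On $\Omega$ we have
\begin{gather*}
|\nabla\bar u|\le C\eps(a/\varrho)^{m-1},\qquad|\nabla^2\bar u|\le C\eps a^{m-1}\varrho^{-m},\\
-\Delta\bar u\ge\tfrac12\eps Z+2\Lambda-C_*(a/\varrho)^{m-1}-o(1).
\end{gather*}
For the last inequality, let $y_i$ be the centre nearest to $x$. If $\varrho\le b_i/2$, use the lower bound for $G_i$. Otherwise $Z=o(1)$, and we use any $G_j$ with $x\in B(y_j,b_j/2)$.

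Note that $|\nabla\bar u|^2|\nabla^2\bar u|\le C\eps^3Z$ and $a|\nabla^2\bar u|\le C(a/\varrho)^{m-1}$. Distinguishing the cases $\varrho\le a^{3/4}$ and $\varrho>a^{3/4}$, we also see that $(a/\varrho)^{m-1}\le a^{1/2}(Z+1)$. By \eqref{coeff}, with $\mathcal A$ and $\mathcal B$ evaluated at $(x,s,\pm\nabla\bar u)$ for an arbitrary $s$,
$$-\mathcal A:\nabla^2\bar u-|\mathcal B|\ge\big(\tfrac12\eps-C\eps^3-o(1)\big)Z+\Lambda-o(1)>0.$$
In view of \eqref{trunc}, neither $u-\bar u$ nor $-u-\bar u$ can have a positive interior maximum. Therefore $|u|\le C_0\eps a<a$.

{\it Conclusion.} The interior estimate on balls of radius $a/2$ now gives
$$|\nabla u|\le C\eps+C_*a<\eps_1\qquad\text{on }D\cap\{\varrho\ge2a\}.$$
Near this set the modifications of the equation are inactive. So $u$ is smooth there, and its graph has zero weighted mean curvature. Choose $a_i\in[2a,3a]$ so that $\partial B(y_i,a_i)$ is transversal to $\partial D$. Let $D'$ be the graph of $u$ over $D\setminus\bigcup_iB(y_i,a_i)$. By \eqref{count} the holes have total area $O(a)$ and total boundary measure at most $C\eps^{-1}\int_U\Lambda$. Passing to the graph changes measures by a factor close to one, and the theorem follows.
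\end{proof}

\section{Examples}
We show that none of the features of Theorem \ref{Tmain} can be dispensed with. Vertical hypersurfaces account for the hypothesis $n\ge2$ and for the term $h$. The term $p$ requires hypersurfaces with many sheets.

\subsection{Vertical planes and cylinders}\label{secvert}
Fix a nonzero $\chi\in C_c^\infty(\RR)$. On the plane $\{z_1=0\}$ of $\Hi^1$ we have $h=p=0$, $\sigma=dz_2\,dt$ and $|\nabla_Sf|=|\partial_{z_2}f|$. For $f=\chi(z_2)\chi(t/\eps)$ the two sides of \eqref{MS} are of order $\eps^{2/3}$ and $\eps$. So the inequality fails when $n=1$.

On the cylinder $\{|z|=1\}$ of $\Hi^n$ we have $p=0$. For $f=\chi(t/L)$ the integral of $|\nabla_Sf|$ stays bounded as $L\to\infty$, while the left side of \eqref{MS} diverges. So $h$ cannot be omitted.

\subsection{Multiple helicoids and the failure of the isoperimetric inequality}
Let $n\ge2$. Let $F$ be a homogeneous holomorphic polynomial of degree $N$ on $\CC^n$, with $dF\ne0$ outside the origin. Set
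\begin{gather*}
\Sigma=\{w:\ 0<|w|<1,\ \operatorname{Im}F(w)=0\},\\
S=W^{-1}(\Sigma)=\{(z,t):\ 0<|z|<1,\ \operatorname{Im}(F(z)e^{2iNt})=0\}.
\end{gather*}
These are smooth, embedded and two-sided. Over $\{F\ne0\}$, the hypersurface $S$ consists of the graphs $\arg F+2Nt\in\pi\mathbb Z$, which are $\pi/(2N)$ apart. They wind like helicoids around $\{F=0\}$. Let $v$ be the Euclidean gradient of
$$\varphi(z)=\log|F(z)|-N|z|^2/2.$$
By the Cauchy--Riemann equations, $\nabla(\arg F+2Nt)=iv$. Euler's identity gives $\langle v,z\rangle=N(1-|z|^2)$, so $v\ne0$. Since $\dv(iv)=0$, on each graph we have
\begin{equation}\label{graph}
d\sigma=\frac{|v|}{2N}\,dz,\qquad p=\frac{2N}{|v|},\qquad h=-\frac{\varphi''(v,iv)}{|v|^3}=\frac{\operatorname{Im}\,(\log F)''(v,v)}{|v|^3}.
\end{equation}
Here $\varphi''$ is the real Hessian and $(\log F)''$ is the holomorphic one. The part of $S$ over $\{F=0\}$ is negligible. By Lemma \ref{Lscrew}, for every function $\omega\ge0$ invariant under $z\mapsto e^{i\vartheta}z$,
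\begin{equation}\label{area}
\int_\Sigma\omega=\frac1\pi\int_{\mathbb B}\omega\,|v|\,dz.
\end{equation}
This applies in particular to $\omega=|h|$.

We choose $F$ at random:
$$F(z)=\sum_{|\gamma|=N}\Big(\frac{N!}{\gamma!}\Big)^{1/2}c_\gamma z^\gamma,$$
where the $c_\gamma$ are independent standard complex Gaussian variables. The covariance of $F$ is $(z\cdot\bar w)^N$, so its law is invariant under the unitary group. Almost surely the discriminant of $F$ is nonzero, that is, $dF\ne0$ outside the origin.

\begin{lemma}\label{Lrandom}
If $|z|=\rho\in(0,1)$, then
$$\mathbb E\,|v(z)|\le\frac{N(1-\rho^2)+C\sqrt N}\rho,\qquad\mathbb E\,\big(|h||v|\big)(z)\le\frac{C\sqrt N}{\rho^2(1-\rho^2)}.$$
\end{lemma}

\begin{proof}
We use complex coordinates $(z_1,z')\in\CC\times\CC^{n-1}$, and we may assume that $z=(\rho,0)$. Write
$$F=c_0z_1^N+\sqrt N\,z_1^{N-1}\,c'\cdot z'+Nz_1^{N-2}q(z')+O(|z'|^3).$$
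Here $c_0$, $c'$ and the quadratic form $q$ are independent, $c_0$ and $c'$ are standard Gaussian, and the coefficients of $q$ have variance at most one. The components of $v$ are given by
$$v_1=\frac{N(1-\rho^2)}\rho,\qquad\overline{v'}=\frac{\sqrt N\,c'}{\rho\,c_0}.$$
As $\mathbb E|c_0|^{-1}<\infty$, the first estimate follows. Expanding the logarithm, we find
$$(\log F)''(v,v)=-\frac{Nv_1^2}{\rho^2}-\frac{2v_1|v'|^2}\rho-|v'|^4+\frac{2Nq(v')}{\rho^2c_0}.$$
The first three terms are real, so they do not contribute to $h$. By \eqref{graph},
$$|h||v|\le\frac{2N\|q\|}{\rho^2|c_0|}\,\frac{|v'|^2}{|v|^2}\le\frac{2N\|q\|}{\rho^2|c_0|}\min\Big\{1,\frac{\kappa^2}{|c_0|^2}\Big\},\qquad\kappa=\frac{|c'|}{\sqrt N(1-\rho^2)}.$$
The density of $|c_0|$ at $s$ is at most $2s$. Hence the expectation in $c_0$ of $|c_0|^{-1}\min\{1,\kappa^2|c_0|^{-2}\}$ is at most $\int_0^\infty2\min\{1,\kappa^2s^{-2}\}\,ds=4\kappa$. Taking the expectation in $c'$ and $q$ gives the second estimate.
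\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcounter}]
Let $\eta=N^{-1/2}\le1/10$. Consider the shell $A=\{\eta<|z|<1-\eta\}$ and its two collars
$$A'=\{\eta<|z|<2\eta\}\cup\{1-2\eta<|z|<1-\eta\}.$$
We integrate the estimates of Lemma \ref{Lrandom} in polar coordinates, recalling that $n\ge2$. By Markov's inequality there is a polynomial $F$, with $dF\ne0$ outside the origin, such that
$$\int_A|v|\,dz\le CN,\qquad\frac1\eta\int_{A'}|v|\,dz\le C\sqrt N,\qquad\int_A|h||v|\,dz\le C\sqrt N\log N.$$
The function $|w|$ has Riemannian gradient of length one, and its level sets are transversal to the cone $\Sigma$. By \eqref{area} and the coarea formula, there are $\rho_1\in(\eta,2\eta)$ and $\rho_2\in(1-2\eta,1-\eta)$ such that $D=\Sigma\cap\{\rho_1\le|w|\le\rho_2\}$ satisfies
$$|D|\le CN,\qquad|\partial D|\le C\sqrt N,\qquad\int_D|h|\le C\sqrt N\log N.$$
Also $|D|\ge cN$, because $|v|\ge N$ on $\{1/4<|z|<1/2\}$.

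Theorem \ref{Tholes} provides a hypersurface $D'\subset\mathbb B$ with zero weighted mean curvature, with $|D'|\asymp N$ and $|\partial D'|\le C\sqrt N\log N$. Let
$$S_N=W^{-1}(D')\cap\{0\le t\le\sqrt N\}.$$
By Lemma \ref{Lscrew}, $S_N$ has no characteristic points, $h\equiv0$, $\sigma(S_N)\ge cN^{3/2}$ and $\sigma_\partial(\partial S_N)\le CN\log N$. The last assertion of the theorem follows from
$$\frac32\cdot\frac{k-1}k=\frac{3n}{2n+1}\ge\frac65.\qedhere$$
\end{proof}

\begin{remark}
By \eqref{graph} and \eqref{area}, the total imaginary curvature of $S$ per unit height is of order $N$, like its perimeter. This is why the example is compatible with \eqref{isop}. The example also shows that \eqref{mono} is false for $\mu=f\sigma$ and $\tau=(|\nabla_Sf|+|h|f)\sigma$: otherwise the proof of Theorem \ref{Tmain} would give \eqref{MS} without $p$.
\end{remark}

\end{document}
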